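# Local indivisibility of Heegner points at supersingular primes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $p$ be a prescribed supersingular prime of an elliptic curve over $\mathbf Q$. Under local conditions at the bad primes, we show that infinitely many quadratic twists have rank one and a generator which is not divisible by $p$ even over $\mathbf Q_p$. For semistable curves the result reads as follows.

**Theorem 1.1.** *Let $E/\mathbf Q$ be a semistable elliptic curve, and let $p\ge5$ be a prime of good supersingular reduction. Suppose that $p\nmid\operatorname{ord}_\ell(j_E)$ for every prime $\ell$ of bad reduction. Then infinitely many quadratic twists $A$ of $E$, with good reduction at $p$, have the following properties.*

1. *$A(\mathbf Q)$ has rank one, and $Ш(A)[p]=0$.*
2. *A generator of $A(\mathbf Q)$ modulo torsion is not divisible by $p$ in $A(\mathbf Q_p)$.*
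3. *The fine Selmer group of $A[p^\infty]$ over the cyclotomic $\mathbf Z_p$-extension $\mathbf Q_\infty$ is zero.*
4. *Pollack's $p$-adic $L$-functions $L^+_p(A)$ and $L^-_p(A)$ together generate the ideal $(X)$ of $\mathbf Z_p[[X]]$.*

Write $e_n=(\operatorname{rk}A(\mathbf Q_n)-\operatorname{rk}A(\mathbf Q_{n-1}))/\varphi(p^n)$ for the layers $\mathbf Q_n$ of $\mathbf Q_\infty$, and $e_0=\operatorname{rk}A(\mathbf Q)$. Let $\Phi_n$ be the $p^n$-th cyclotomic polynomial in $1+X$. Two problems are recorded in [KP, Problems 0.7 and 3.2].

- Greenberg asked whether the dual fine Selmer group has characteristic power series $\prod_{n\ge0,\,e_n\ge1}\Phi_n^{e_n-1}$.
- Kurihara and Pollack asked whether $\gcd(L_p^+,L_p^-)=X^{e_0}\prod_{n\ge1,\,e_n\ge1}\Phi_n^{e_n-1}$.

Both formulas hold for the curves of Theorem 1.1, as does Conjecture A of Coates and Sujatha [CS].

Theorem 1.1 follows from a statement about Heegner points, which also allows additive reduction. Let $E$ have conductor $N$ and good supersingular reduction at $p\ge5$.

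**Assumption 1.2.** Each prime $\ell\mid N$ satisfies one of the following:

- (a) $\ell\,\|\,N$ and $p\nmid\operatorname{ord}_\ell(j_E)$;
- (b) $\ell^2\mid N$ and $H^0(\mathbf Q_\ell,\operatorname{ad}^0E[p](1))=0$.

Let $d<0$ and $\Delta>1$ be coprime fundamental discriminants which are prime to $2Np$ and are squares modulo $4N$. The genus character of $\mathbf Q(\sqrt{d\Delta})$ defines a Heegner point $y_{\Delta,d}$ on the quadratic twist $E^\Delta(\mathbf Q)$; see §8.

**Theorem 1.3.** *Suppose that Assumption 1.2 holds and that $E$ has root number $-1$. Then there is a $d$ such that $y_{\Delta,d}\notin pE^\Delta(\mathbf Q_p)$ for infinitely many $\Delta$.*

In §9 we deduce the conclusions of Theorem 1.1 for every $E$ satisfying Assumption 1.2, of either root number.

### 1.1. Comparison with earlier work

Properties (1) and (2) are the elliptic analogue of a real quadratic field having class number and normalized $p$-adic regulator prime to $p$. Such fields exist for every $p\ge5$ [By]. For elliptic curves of positive rank, the two problems above have been studied through criteria and computations for individual curves [KP], [Wu], and through conditional results [LS], [Le]. We know of no earlier result giving infinitely many curves with properties (1) and (2) at a fixed supersingular prime $p\ge7$.

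Kriz and Li [KL] control $p$-adic logarithms of Heegner points in twist families when $p=2$ or $p$ is Eisenstein. Bhargava and Skinner [BS] control the localization of $5$-Selmer groups for curves ordered by height. Burungale [Bu] proves non-vanishing modulo $p$ in towers of ring class characters, which do not give elliptic curves over $\mathbf Q$.

In rank zero, Ono and Skinner [OS] and Bruinier [Bru] find twists with $Ш[p]=0$ when $p$ lies outside a finite set depending on $E$. Prasanna [Pr] discusses Kolyvagin's question about a prescribed $p$, and relates it to congruences between forms of half-integral weight. In the setting of Theorem 1.3 we find, as a by-product, that $E^d$ has trivial $p$-Selmer group and algebraic central $L$-value prime to $p$.

### 1.2. The method

We first show that a space of cusp forms of weight $3/2$ is free over the Hecke algebra. The argument is Diamond's form of the Taylor–Wiles method [Di], applied to coherent cohomology as in [CG1], [CG2], and shortened by Brochard's criterion [Bro]. It requires a vanishing theorem in weight $1/2$ modulo $p$.

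Freeness gives a principal part $P$, attached to $E$, which no weight $1/2$ form modulo $p$ realizes. Since $a_p(E)=0$, the Hecke translate of $P$ at $p$ is realized by a form $H$. If the Heegner points were locally divisible by $p$, the twisted Borcherds products of Bruinier and Ono [BO] would force congruences among the coefficients of $H$. The theta operator shows that these congruences cannot all hold.

Both steps compare the Hecke operator at $p$ in low weight with the one in higher weight through the Hasse invariant. This is the doubling technique of Wiese [Wi] and Calegari–Geraghty [CG1]. Its version with $q$-expansions and theta operators appears in [CG2, §8]. That logarithms of Heegner points should be coefficients of $p$-adic forms of half-integral weight goes back to Jochnowitz [Jo]. Related $p$-adic corrections of mock modular forms appear in [GKO].

### 1.3. Scope

We do not treat ordinary primes, the primes $2$ and $3$, or curves violating Assumption 1.2. The problems of Greenberg and Kurihara–Pollack for an arbitrary curve remain open. The complex and $p$-adic Gross–Zagier formulas [GZ], [Ko] are used only for property (4) and the statement about $L$-values.

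## 2. Notation

Let $k=\overline{\mathbf F}_p$ and $\mathcal O=W(k)$. Identify an algebraic closure of $\mathcal O[1/p]$ with $\mathbf C$. Let $\epsilon$ be the cyclotomic character and $\omega$ its reduction.

Until §9.4, the curve $E$ satisfies the hypotheses of Theorem 1.3. Let $f=\sum a_nq^n$ be its newform, so that $a_p=0$, and let $\bar\rho=E[p]$. By [Se, §1.11], $\bar\rho(I_p)$ is a full non-split Cartan subgroup, and Frobenius exchanges its two eigenlines. Hence $\bar\rho^{I_p}=0$, and $\bar\rho|G_{\mathbf Q(\zeta_p)}$ is absolutely irreducible.

Let $\mathbb T=\mathbf Z[t_\ell:\ell\nmid2Np]$ be a polynomial ring. Define $\lambda:\mathbb T\to\mathbf Z$ by $\lambda(t_\ell)=a_\ell$, and put $\mathfrak m=(p,\ker\lambda)$. The variable $t_\ell$ acts on $J=J_0(N)$ as $T_\ell$. Let $\mathbf T$ be the image of $\mathbb T$ in $\operatorname{End}J$, and $\mathbf T_{\mathfrak m}$ its completion. After an isogeny of degree prime to $p$, we may assume that $E=J/(\ker\lambda)J$. Let $\pi:J\to E$ be the quotient map.

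## 3. Two results from commutative algebra

**Theorem 3.1** ([Bro, Theorem 1.1]). *Let $A\to B$ be a local map of Noetherian local rings with $\operatorname{edim}B\le\operatorname{edim}A$. Then every finitely generated $B$-module which is flat over $A$ is free over $B$.*

The next lemma will replace a precise knowledge of the level of the Shimura lift.

**Lemma 3.2.** *Let $\Xi$ be a product of cyclic $p$-groups, each of order at least $p^n$, and let $\mathfrak a\subset\mathcal O[\Xi]$ be the augmentation ideal. Let $x,y$ be endomorphisms of a finite free $\mathcal O[\Xi]$-module $\mathcal M$ with $xy=0$. If $c=\det(y\mid\mathcal M/\mathfrak a\mathcal M)$ satisfies $2\operatorname{ord}_p(c)<n$, then $x$ acts as zero on $\mathcal M/(p,\mathfrak a^2)\mathcal M$.*

*Proof.* Let $\delta=\det y\in c+\mathfrak a$. Multiplying $xy=0$ by the adjugate of $y$ gives $\delta x=0$. Since $c^2\equiv\delta(2c-\delta)\bmod\mathfrak a^2$, the map $c^2x$ kills $\mathcal M/(p^n,\mathfrak a^2)\mathcal M$. This module is free over $\mathcal O/p^n$, so $x$ vanishes on it modulo $p$. ∎

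## 4. Galois deformations

For a finite set $Q$ of primes not dividing $2Np$, let $R_Q$ classify the deformations of $\bar\rho$ which:

- have determinant $\epsilon$ and are finite flat at $p$;
- are unramified outside $NpQ$;
- at each $\ell\,\|\,N$, carry $I_\ell$ into a conjugate of the upper unipotent subgroup.

We extend scalars so that $R_Q$ is a complete local $\mathcal O$-algebra. We also write $Q$ for the product of its elements.

**Proposition 4.1.** *For every $n\ge1$ there is a set $Q$ with $\operatorname{edim}(R_Q/p)\le\#Q$ such that each $v\in Q$ satisfies $v\equiv1\bmod p^n$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues $\alpha_v,\beta_v$.*

*Proof.* This is the argument of [DDT, Theorem 2.49], which uses the absolute irreducibility of $\bar\rho|G_{\mathbf Q(\zeta_p)}$. At $\ell\,\|\,N$, the representation $\bar\rho$ is ramified by Assumption 1.2(a), so our condition is the minimal one. At $\ell^2\mid N$, the local term in the Greenberg–Wiles formula is $\dim H^2(\mathbf Q_\ell,\operatorname{ad}^0\bar\rho)$, which is zero by Assumption 1.2(b). ∎

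Let $\Xi$ be the maximal $p$-quotient of $(\mathbf Z/Q)^\times$. At $v\in Q$, every deformation is a sum of two characters. Restricting the one lifting $\alpha_v$ to inertia makes $R_Q$ an $\mathcal O[\Xi]$-algebra with $R_Q/\mathfrak a=R_\emptyset$ [DDT, §2.8].

**Lemma 4.2.** *Let $B$ be a reduced finite flat local $\mathcal O$-algebra. Let $\rho:G_{\mathbf Q}\to\mathrm{GL}_2(B)$ lift $\bar\rho$, have determinant $\epsilon$, be finite flat at $p$, and be unramified outside $2NpQ$. There are an ideal $\mathfrak b\subset B$ and an element $y\in B$ such that:*

1. *$\rho\bmod\mathfrak b$ is classified by $R_Q$, and $y\mathfrak b=0$;*
2. *$y$ is a polynomial in the traces of finitely many elements of $G_{\mathbf Q}$, where neither the polynomial nor the elements depend on $B$, $\rho$ or $Q$;*
3. *this polynomial is non-zero on the representation attached to any eigenform in $S_2(\Gamma_0(N))$.*

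*Proof.* We must impose conditions at the primes $\ell\,\|\,N$, and at $\ell=2$ if $N$ is odd. At these primes $\rho(I_\ell)$ is pro-$p$, so it is generated by the image of a lift $\sigma_\ell$ of a generator of tame inertia. At each characteristic zero point of $B$, the eigenvalues $\zeta^{\pm1}$ of $\rho(\sigma_\ell)$ satisfy $\zeta^{\ell^2-1}=1$.

For $\ell\,\|\,N$, put
$$\mathfrak b_\ell=(\operatorname{tr}\rho(\sigma_\ell)-2),\qquad y_\ell=\prod_{\zeta^{\ell^2-1}=1,\ \zeta\ne1}\bigl(\operatorname{tr}\rho(\sigma_\ell)-\zeta-\zeta^{-1}\bigr).$$
Modulo $\mathfrak b_\ell$, the matrix $\rho(\sigma_\ell)$ has characteristic polynomial $(X-1)^2$ and is residually non-scalar. It is therefore conjugate to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

For $\ell=2\nmid N$, let $\mathfrak b_2$ be generated by the entries of $\rho(\sigma_2)-1$, and put $y_2=(\operatorname{tr}\rho(\mathrm{Frob}_2))^2-9$ for a fixed lift of Frobenius. Here $\zeta^3=1$ and $\zeta$ reduces to $1$, so $\zeta=1$. If $\rho(\sigma_2)\ne1$ at a point, then Frobenius has eigenvalues $\pm(1,2)$ there.

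In each case $y_\ell\mathfrak b_\ell=0$, because $B$ is reduced. Take $\mathfrak b=\sum\mathfrak b_\ell$ and $y=\prod y_\ell$. Part (3) follows from the unipotence of inertia at $\ell\,\|\,N$ and the bound $|a_2|\le2\sqrt2$. ∎

## 5. Forms of half-integral weight

### 5.1. Integral structures and Hecke operators

Let $4\mid M$ and $p\nmid M$. For $\kappa\in\frac12\mathbf Z$, let $A_\kappa(M)$ be the module of weakly holomorphic forms of weight $\kappa$ on $\Gamma(M)$, for the theta multiplier, with expansion in $\mathcal O((q^{1/M}))$. If $24\mid M$, then
$$A_\kappa(M)=\eta^{2\kappa}\,\mathcal O[Y(M)],$$
where $Y(M)$ is the open modular curve, which is smooth and affine over $\mathcal O$ with irreducible fibres. It follows that $\mathrm{Mp}_2(\mathbf Z)$ preserves $A_\kappa(M)$ for all $M$. It acts through a finite quotient $G_M$.

We regard $\bar A_\kappa(M)=A_\kappa(M)/p$ as a subspace of $k((q^{1/M}))$. An element is *holomorphic* if none of its $G_M$-translates has a negative exponent. For $24\mid M$, the holomorphic elements form $H^0(X(M)_k,\mathcal L^{2\kappa})$, where $\mathcal L=\mathcal O(\operatorname{div}\eta)$. By a degree count, they vanish for $\kappa<0$ and lift to holomorphic forms over $\mathcal O$ for $\kappa\ge2$.

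Let $\kappa\notin\mathbf Z$ and $\ell\nmid M$. Define $U_\ell$, $\Lambda_\ell$ and $V_\ell$ by replacing the coefficient $a(n)$ of $q^n$ with
$$a(\ell^2n),\qquad\Bigl(\tfrac{(-1)^{\kappa-1/2}n}{\ell}\Bigr)a(n),\qquad a(n/\ell^2)$$
respectively. The spherical Hecke operator at $\ell$ commutes with $G_M$. By [Sh, Theorem 1.7], it is
$$T_\ell F=U_\ell(F|\gamma_\ell^{-1})+\ell^{\kappa-3/2}\Lambda_\ell F+\ell^{2\kappa-2}V_\ell(F|\gamma_\ell).\tag{5.1}$$
Here $\gamma_\ell\in G_M$ is the diamond operator, which is trivial if $\ell\equiv1\bmod M$. Thus $T_\ell$ is Shimura's $T(\ell^2)$ divided by $\gamma_\ell$.

**Lemma 5.1.** *Let $24\mid M$, and let $W$ be an $\mathcal O$-lattice with an action of $G_M$. Then $A_\kappa(M)\otimes W$ is cohomologically trivial. In particular, its $G_M$-invariants commute with reduction modulo $p$.*

*Proof.* A Sylow $p$-subgroup fixes $\eta$. It acts freely on $Y(M)$, because elliptic curves in characteristic $0$ or $p$ have automorphism groups of order prime to $p$. So $\mathcal O[Y(M)]$ contains an element of trace one for this subgroup. ∎

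### 5.2. Two lemmas on $q$-expansions

Since $E_{p-1}\equiv1\bmod p$, we have $\bar A_\kappa(M)\subset\bar A_{\kappa+p-1}(M)$. For $24\mid M$, the *filtration* $w(F)$ of a non-zero $F\in\bar A_\kappa(M)$ is the least $\kappa'\equiv\kappa\bmod(p-1)$ with $F\in\bar A_{\kappa'}(M)$. Let $\theta=q\,d/dq$.

**Lemma 5.2.** *The operator $\theta$ maps $\bar A_\kappa(M)$ to $\bar A_{\kappa+p+1}(M)$ and commutes with $G_M$. If $p\nmid2w(F)$, then $\theta F\ne0$ and $w(\theta F)=w(F)+p+1$.*

*Proof.* Let $\partial=\theta-\frac\kappa{12}E_2$ be the Serre derivative. Then
$$\theta F\equiv E_{p-1}\,\partial F+\tfrac\kappa{12}E_{p+1}F\pmod p.$$
The forms $E_{p-1}$ and $E_{p+1}$ have no common zero modulo $p$. So if $p\nmid2\kappa$, the right side is divisible by $E_{p-1}$ only when $F$ is. ∎

**Lemma 5.3.** *Let $F\in\bar A_\kappa(M)$ and $\ell\nmid Mp$. If all exponents of $F$ lie in $\ell M^{-1}\mathbf Z$, then $F$ is constant.*

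*Proof.* Replacing $F$ by $F^2$, we may assume that $\kappa\in\mathbf Z$. The principal congruence subgroup of level $M$ in $\mathrm{SL}_2(\mathbf Z[1/\ell])$ acts on $\bigcup_j\bar A_\kappa(M\ell^j)$. This extends to a smooth action of $\mathrm{SL}_2(\mathbf Q_\ell)$. The form $F$ is fixed by $\mathrm{SL}_2(\mathbf Z_\ell)$ and by translation by $M/\ell$, and these generate $\mathrm{SL}_2(\mathbf Q_\ell)$. So $F$ is fixed by translation by $M/\ell^j$ for every $j$. ∎

### 5.3. Vanishing in weight $1/2$

Let $t_\ell$ act as $\ell T_\ell$ in weight $1/2$, and as $T_\ell$ in weight $3/2$. We use this notation for $\ell=p$ as well. Suppose that $24N\mid M$. Let $\mathfrak n$ be the maximal ideal $(p,t_\ell-a_\ell)$ of $\mathcal O[t_\ell:\ell\equiv1\bmod M,\ \ell\ne p]$.

**Proposition 5.4.** *The space $\mathcal V=H^0(X(M)_k,\mathcal L)_{\mathfrak n}$ is zero.*

*Proof.* By (5.1), $t_pF\equiv\Lambda_pF+V_p(F|\gamma_p)\bmod p$. This operator commutes with $G_M$ and creates no negative exponents, so it preserves $\mathcal V$. Moreover $U_pt_pF=F|\gamma_p$. Hence $t_p$ is injective on $\mathcal V$, and so bijective. It follows that $U_p$ also maps $\mathcal V$ bijectively to itself.

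Now regard $\mathcal V$ as a space of holomorphic forms of weight $p-\frac12$. There $T_p$ acts as $F\mapsto U_p(F|\gamma_p^{-1})$, which is invertible on $\mathcal V$. Suppose that $\mathcal V\ne0$. The Deligne–Serre lifting lemma gives an eigenform of weight $p-\frac12$ in characteristic zero whose $T_p$-eigenvalue is a unit, and whose $T_\ell$-eigenvalue is congruent to $a_\ell/\ell$ for $\ell\equiv1\bmod M$.

If this form is not cuspidal, its constant terms show that the latter eigenvalue is $1+\ell^{2p-3}$. If it is cuspidal, its Shimura lift is an ordinary eigenform of weight $2p-2$ and level prime to $p$. In both cases, Chebotarev's theorem over $\mathbf Q(\zeta_M)$ shows that $\bar\rho\otimes\omega^{-1}$ has trace $1+\omega^{-1}$ on $I_p$. Then every element of $\bar\rho(I_p)$ has the eigenvalue $1$, which is false. ∎

**Proposition 5.5.** *Let $S_{3/2}(M)\subset A_{3/2}(M)$ be the module of cusp forms. Then $S_{3/2}(M)_{\mathfrak n}$ is projective over $\mathcal O[G_M]$.*

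*Proof.* Let $\mathcal P(M)$ be the module of principal parts at all cusps, and put $H^i=H^i(X(M),\mathcal L)$. There is an exact sequence
$$0\to H^0\to A_{1/2}(M)\to\mathcal P(M)\to H^1\to0.$$
For $\ell\equiv1\bmod M$, let $t_\ell$ act on $\mathcal P(M)$ by the same formula at every cusp. The sequence is then equivariant for these operators and for $G_M$.

The module $\mathcal P(M)$ is induced from a cusp stabilizer, whose order is prime to $p$. With Lemma 5.1, both middle terms are therefore cohomologically trivial. This gives Hecke equivariant isomorphisms of Tate cohomology $\hat H^i(G,H^1)\simeq\hat H^{i+2}(G,H^0)$ for all subgroups $G\subset G_M$.

By Proposition 5.4, $H^0_{\mathfrak n}=0$ and $H^1_{\mathfrak n}[p]=0$. So $H^1_{\mathfrak n}$ is free over $\mathcal O$ and cohomologically trivial, hence projective. By Serre duality, its $\mathcal O$-dual is $S_{3/2}(M)_{\mathfrak n}$, since (5.1) shows that the operators $t_\ell$ in weights $1/2$ and $3/2$ are adjoint for the residue pairing. ∎

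### 5.4. Vector-valued forms

Consider forms for $\mathrm{Mp}_2(\mathbf Z)$ with values in the Weil representation of $(\mathbf Z/2N,\,r^2/4N)$ if $\kappa\equiv\frac12\bmod2$, and in its dual if $\kappa\equiv\frac32\bmod2$. They have expansions
$$F=\sum_{r\bmod2N}\ \sum_{D\equiv r^2\ (4N)}c_F(D,r)\,q^{\pm D/4N}\mathfrak e_r,\qquad c_F(D,-r)=c_F(D,r),$$
with the sign $+$ in the first case and $-$ in the second. A *form modulo $p$* is a $G_M$-invariant element of $\bar A_\kappa(M)\otimes k[\mathbf Z/2N]$, where $M=24N$. By Lemma 5.1 it lifts to a form over $\mathcal O$, whose components lie in $A_\kappa(4N)$. From now on we rescale $\theta$ so that it multiplies $c_F(D,r)$ by $D$.

On vector-valued forms we multiply (5.1) by the sign $(N/\ell)$. This gives the usual operator [EZ, §4]:
$$c_{T_\ell F}(D,r)=c_F(\ell^2D,\ell r)+\ell^{\kappa-3/2}\Bigl(\frac D\ell\Bigr)c_F(D,r)+\ell^{2\kappa-2}c_F(D/\ell^2,r/\ell).\tag{5.2}$$

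For $\ell^2\mid N$, let $\mathrm{pr}_\ell$ be the averaging projector onto the functions on $\mathbf Z/2N$ which are supported on $\ell\mid r$ and invariant under translation by $2N/\ell$. It commutes with the Weil representation and with (5.2). Its image is the Weil representation for $N/\ell^2$. Call $F$ *new* if it is killed by every $\mathrm{pr}_\ell$.

**Lemma 5.6.** *Let $F$ be a non-zero new form modulo $p$ which is an eigenvector for all $T_\ell$ with $\ell\nmid2Np$. Suppose that $c_F(D,r)=0$ whenever $p\mid D$. Then for every positive integer $m$ there is a squarefree $D$, prime to $2Npm$, with $c_F(D,r)\ne0$ for some $r$.*

*Proof.* Let $W\subset k[\mathbf Z/2N]$ be the span of the coefficient vectors of $F$. It is a subrepresentation. The Weil representation is a tensor product of factors indexed by the primes $\ell\mid2N$. By the Chinese remainder theorem, $W$ is stable under each factor.

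Let $W'$ be a subspace which is stable under the factor at $\ell$, and which is killed by $\mathrm{pr}_\ell$ if $\ell^2\mid N$. We claim that if all its elements are supported on $\ell\mid r$, then $W'=0$. By the Fourier transform, its elements are invariant under translation by $2N/\ell$. There are three cases.

- If $\ell\,\|\,2N$, this translation moves the support off itself, so $W'=0$.
- If $\ell=2$ and $2\,\|\,N$, translation by $N$ changes the sign of $e^{2\pi ir^2/4N}$ for even $r$. Stability under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ then forces $W'=0$.
- If $\ell^2\mid N$, then $\mathrm{pr}_\ell$ fixes $W'$, so $W'=0$.

Restricting functions to $\ell\nmid r$ commutes with the factors and projectors at the other primes. Applying the claim one prime at a time, we find a non-zero component $F_r$ with $(r,2N)=1$. Its indices $D$ are prime to $2N$, and in particular non-zero.

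Let $\ell\mid m$ and $\ell\nmid2Np$. Deleting the terms with $\ell\mid D$ multiplies the level by $\ell^2$, and leaves a non-zero form by Lemma 5.3. Repeating this, we find a non-zero coefficient of $F$ with $D$ prime to $2Npm$. By (5.2), such a coefficient with $|D|$ minimal has $D$ squarefree. ∎

## 6. Freeness in weight $3/2$

Let $S$ be the module of vector-valued cusp forms of weight $3/2$ over $\mathcal O$. Its complexification is the space of Jacobi cusp forms of weight $2$ and index $N$. By Skoruppa and Zagier [SZ], this space is isomorphic, compatibly with all $T_\ell$ for $\ell\nmid N$, to a subspace of $S_2(\Gamma_0(N))$ containing every newform of level $N$ and root number $-1$.

So $\mathbf T$ acts on $S$, and there is an eigenform $\phi\in S\setminus pS$ with the eigenvalues of $f$. It is new, since $f$ does not occur at any level $N/\ell^2$. Put $\mathcal H=\operatorname{Hom}_{\mathcal O}(S_{\mathfrak m},\mathcal O)$.

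**Theorem 6.1.** *The module $\mathcal H/p$ is free over $\mathbf T_{\mathfrak m}\otimes k$.*

### 6.1. Auxiliary level

Let $Q$ be as in Proposition 4.1, and let $\Gamma_Q=\ker(\Gamma_0(Q)\to\Xi)$. For a group $\Gamma\supset\Gamma_Q$, define $S(\Gamma)$ like $S$, with the preimage of $\Gamma$ in place of $\mathrm{Mp}_2(\mathbf Z)$.

The operators $T_\ell$ for $\ell\nmid2NpQ$ and the group $\Xi$ act semisimply on $S(\Gamma_Q)[1/p]$. They commute with the operators $U_v$ for $v\in Q$, which replace $c(D,r)$ by $c(v^2D,vr)$. Let $S_Q$ be the localization of $S(\Gamma_Q)$ at the maximal ideal on which $T_\ell\equiv a_\ell$ and $U_v\equiv\alpha_v$. Let $\mathbf T_Q$ be the reduced $\mathcal O$-algebra generated by these $T_\ell$ on $S_Q$.

**Lemma 6.2.** *The module $S_Q$ is free over $\mathcal O[\Xi]$.*

*Proof.* Take $M=24NQ$. By Proposition 5.5, $S_{3/2}(M)_{\mathfrak n}\otimes\mathcal O[\mathbf Z/2N]$ is projective over $\mathcal O[G_M]$. Its invariants under the preimage of $\Gamma_Q$ are therefore projective over the local ring $\mathcal O[\Xi]$. They contain $S_Q$ as a direct summand. ∎

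**Lemma 6.3.** *There is a lift $\rho_Q:G_{\mathbf Q}\to\mathrm{GL}_2(\mathbf T_Q)$ of $\bar\rho$ with $\operatorname{tr}\rho_Q(\mathrm{Frob}_\ell)=T_\ell$ which satisfies the hypotheses of Lemma 4.2. The action of $\Xi$ defined by inertia at $Q$ agrees with the diamond action, up to inversion.*

*Proof.* Let $F\in S_Q\otimes\mathbf C$ be an eigenform with eigenvalues $\lambda_\ell$ and $u_v$, and with character $\psi$ on $\Xi$. Choose a function $\xi$ on $\mathbf Z/2N$, transforming under $(\mathbf Z/2N)^\times$ by a character $\chi$, such that $\sum_r\xi(r)F_r(4Nz)\ne0$. This sum is a scalar cusp form of level dividing $16N^2Q$ and character $\psi\chi$. Its eigenvalues for Shimura's operators are $\psi\chi(\ell)\lambda_\ell$ and $\chi(v)u_v$. It is orthogonal to unary theta series, since $\bar\rho$ is irreducible.

Take its Shimura lift [Sh], [Ci], and twist by $\chi^{-1}$. We obtain a cuspidal eigenform $g$ of weight $2$ and character $\psi^2$, of level dividing $(2N)^aQ$ for some $a$, with eigenvalues $\psi(\ell)\lambda_\ell$ and $u_v$. The representation $\rho_g\otimes\psi^{-1}$ has traces $\lambda_\ell$ and determinant $\epsilon$, and it is finite flat at $p$. By Carayol's lemma, the product of these representations descends to $\mathbf T_Q$.

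If $\psi$ is ramified at $v$, then $\rho_g|G_{\mathbf Q_v}$ has an unramified summand with Frobenius eigenvalue $u_v\equiv\alpha_v$. If $\psi$ is unramified at $v$, then $g$ is old at $v$, because $\alpha_v/\beta_v\ne1$ and $v\equiv1\bmod p$. In both cases inertia acts through $\psi^{-1}$ on the summand of $\rho_g\otimes\psi^{-1}$ lifting $\alpha_v$. ∎

**Lemma 6.4.** *There is an isomorphism $S_{\mathfrak m}\simeq(S_Q)^\Xi$ commuting with $T_\ell$ for $\ell\nmid2NpQ$.*

*Proof.* We add the primes of $Q$ one at a time. Consider the map from level $\Gamma_0(Q')$ to level $\Gamma_0(Q'v)$, on localized spaces, given by inclusion followed by projection to the part where $U_v\equiv\alpha_v$. Since $\alpha_v\beta_v=1$ and $\alpha_v\ne\beta_v$, we have $\alpha_v\notin\{0,\pm1\}$.

We first compare ranks. A representation of the metaplectic group at $v$ with an Iwahori-fixed vector is a subquotient of a genuine unramified principal series. That series has a one-dimensional space of spherical vectors, and a two-dimensional space of Iwahori invariants on which $U_v$ has eigenvalues $u$ and $v/u$. It is irreducible unless $u\in\{\pm1,\pm v\}$; see [Wa], [GS]. So every local representation which contributes here is the full principal series, and it contributes one dimension to each side. The ranks are therefore equal.

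It remains to prove injectivity modulo $p$. A non-zero kernel contains an eigenvector $F$ for the $T_\ell$ with $\ell\nmid2NpQ$. On the source, $T_v$ is a trace of Frobenius, so it lies in the algebra generated by these operators. Thus $T_vF=(\alpha_v+\beta_v)F$.

By (5.2), $U_vT_vF=U_v^2F+vF$, so $(U_v-\alpha_v)(U_v-\beta_v)F=0$. As $F$ is in the kernel, $U_vF=\beta_vF$. Subtracting this from (5.2) gives
$$\alpha_v\,c_F(D,r)=\Bigl(\frac Dv\Bigr)c_F(D,r)+c_F(D/v^2,r/v).$$
A non-zero coefficient with $|D|$ minimal now gives $\alpha_v\in\{0,\pm1\}$, a contradiction. ∎

### 6.2. Proof of Theorem 6.1

Apply Lemma 4.2 to the Galois representation over $\mathbf T_{\mathfrak m}\otimes\mathcal O$. By part (3), $c=\det(y\mid\mathcal H)$ is non-zero. Choose $Q$ as in Proposition 4.1 with $n>2\operatorname{ord}_p(c)$.

Put $\mathcal H_Q=\operatorname{Hom}_{\mathcal O}(S_Q,\mathcal O)$. By Lemmas 6.2 and 6.4, it is free over $\mathcal O[\Xi]$, with $\mathcal H_Q/\mathfrak a\mathcal H_Q\simeq\mathcal H$. Apply Lemma 4.2 to $\rho_Q$. By part (2), the resulting element $y$ again has determinant $c$ on $\mathcal H$. Lemma 3.2 then shows that $\mathfrak b$ kills $\mathcal H_Q/(p,\mathfrak a^2)\mathcal H_Q$.

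This quotient is thus a module over $R_Q/(p,\mathfrak a^2)$, compatibly with the action of $\Xi$ by Lemma 6.3. It is free over $k[\Xi]/\mathfrak a^2$, which has embedding dimension $\#Q$. By Theorem 3.1 it is free over $R_Q/(p,\mathfrak a^2)$. Reducing modulo $\mathfrak a$, we find that $\mathcal H/p$ is free over $R_\emptyset/p$. It is non-zero, and $R_\emptyset/p$ acts on it through its quotient $\mathbf T_{\mathfrak m}\otimes k$. So these two rings are equal. ∎

## 7. $q$-expansions in weight $1/2$

### 7.1. Principal parts

A *principal part* is a finitely supported integer-valued function $P$ on the pairs $(D,r)$ with $D<0$ and $D\equiv r^2\bmod4N$, satisfying $P(D,-r)=P(D,r)$. Let $\mathcal A$ be the group of weakly holomorphic vector-valued forms of weight $1/2$ with integer coefficients. Write $\operatorname{pp}(F)$ for the principal part of $F\in\mathcal A$.

For $\ell\nmid2N$, including $\ell=p$, the operator $t_\ell$ acts on $\mathcal A$ and on principal parts by
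$$(t_\ell c)(D,r)=\ell\,c(\ell^2D,\ell r)+\Bigl(\frac D\ell\Bigr)c(D,r)+c(D/\ell^2,r/\ell).\tag{7.1}$$
It is adjoint to $T_\ell$ on $S$ for the pairing $\langle P,g\rangle=\sum P(D,r)c_g(D,r)$. By the residue theorem, principal parts of weakly holomorphic forms are orthogonal to $S$.

Call $P$ *admissible* if
$$\langle(t_\ell-a_\ell)P,S\rangle=0\ \text{ for all }\ell\nmid2N,\qquad\text{and}\qquad\langle P,S\rangle\not\subset p\mathcal O.$$
If $P$ is admissible and $\tau\in\mathbb T\setminus\mathfrak m$, then $\tau P$ is admissible.

The annihilator of $\ker\lambda$ in $\mathbf T$ is a saturated subgroup of rank one. Let $e\in\mathbb T$ map to a generator. Then $e$ is non-zero in $\mathbf T_{\mathfrak m}/p$, and the endomorphism $e$ of $J$ factors through $\pi$.

**Lemma 7.1.** *There is a pair $(d,r_0)$, with $d<0$ a fundamental discriminant prime to $2Np$, such that $eP_0$ is admissible. Here $P_0$ is the sum of the indicator functions of $(d,r_0)$ and $(d,-r_0)$.*

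*Proof.* The non-zero components of $\phi\bmod p$ have filtration $3/2$, because there are no holomorphic forms of negative weight. So $\theta\phi\ne0$ by Lemma 5.2. Lemma 5.6, applied to $\theta^{p-1}\phi$, gives $(d,r_0)$ with $c_\phi(d,r_0)$ a unit.

The functional $\langle P_0,\cdot\rangle\in\mathcal H$ takes a unit value at $\phi$, so it does not lie in $\mathfrak m\mathcal H$. By Theorem 6.1 it is part of a basis of $\mathcal H/p$ over $\mathbf T_{\mathfrak m}\otimes k$. Hence $\langle eP_0,\cdot\rangle$ is non-zero modulo $p$. The first condition holds because $e\,S_2(\Gamma_0(N))=\mathbf Cf$. ∎

**Lemma 7.2.** *Some $\tau_0\in\mathbb T\setminus\mathfrak m$ kills every holomorphic form in $\mathcal A$. If $P$ is orthogonal to $S$, then $\tau P\in\operatorname{pp}(\mathcal A)$ for some $\tau\in\mathbb T\setminus\mathfrak m$.*

*Proof.* The holomorphic elements of $\mathcal A/p$ form a finite group. By Proposition 5.4, $\mathfrak m$ is not in its support. The same then holds for the lattice of holomorphic forms in $\mathcal A$. Choose $\tau_0\notin\mathfrak m$ killing both.

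By Serre duality [Bo, Theorem 3.1] and the existence of rational bases [McG], we have $mp^aP=\operatorname{pp}(F)$ for some $F\in\mathcal A$ and some integer $m$ prime to $p$. If $a>0$, then $F\bmod p$ is holomorphic, so $\tau_0F\in p\mathcal A$. By induction on $a$, we may take $\tau=m\tau_0^a$. ∎

### 7.2. A non-zero form modulo $p$

For $H\in\mathcal A$, define
$$\mathcal G(H)=\sum_{(D/p)=-1}\bigl(c_H(D,r)+c_H(p^2D,pr)\bigr)q^{D/4N}\mathfrak e_r\pmod p.$$
By (7.1), the map $\mathcal G$ commutes with $\mathbb T$ and kills $t_p\mathcal A$.

**Proposition 7.3.** *Suppose that $\operatorname{pp}(H)=t_pP$. Then $\mathcal G(H)$ is a holomorphic form modulo $p$ of weight $p^2+p-\frac32$. If $P$ is admissible, then $\mathcal G(H)\ne0$.*

*Proof.* Let $H_1$ be the reduction of $T_p(E_{p-1}H)$, which has weight $\kappa=p-\frac12$. By (5.2), its coefficients are $c_H(p^2D,pr)$. By (7.1), its principal part is $P\bmod p$. Put $F=H+H_1$, of weight $\kappa$. Then
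$$\mathcal G(H)=\tfrac12\bigl(\theta^{p-1}-\theta^{(p-1)/2}\bigr)F,$$
so $\mathcal G(H)$ has the stated weight. For $D<0$ with $(D/p)=-1$, its coefficient is $-P(D,r)+P(D,r)=0$. So it is holomorphic.

Now let $P$ be admissible. If $H_1$ had weight $1/2$, it would lift to a form of weight $1/2$ over $\mathcal O$ with principal part congruent to $P$. This would give $\langle P,S\rangle\subset p\mathcal O$, which is false. Since $H$ does have weight $1/2$, some component $F_r$ has filtration exactly $\kappa$.

We have $\kappa+i(p+1)\equiv i-\frac12\not\equiv0\bmod p$ for $0\le i\le(p-1)/2$. Lemma 5.2 therefore gives
$$w(\theta F_r)=\kappa+p+1,\qquad w(\theta^{(p+1)/2}F_r)=\kappa+(p+1)^2/2.$$
These differ, so $2\theta\,\mathcal G(H)=\theta F-\theta^{(p+1)/2}F$ is non-zero. ∎

**Proposition 7.4.** *There are $\tau\in\mathbb T\setminus\mathfrak m$ and $H\in\mathcal A$, with $\operatorname{pp}(H)=t_p\tau eP_0$, such that $\mathcal G(H)$ is non-zero, new, and killed by $\mathfrak m$.*

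*Proof.* Since $a_p=0$, the principal part $t_peP_0$ is orthogonal to $S$. Lemma 7.2 gives $H$ with $\operatorname{pp}(H)=t_pP$, where $P=\tau eP_0$. As $P$ is supported on $(r,2N)=1$, it is killed by every $\mathrm{pr}_\ell$. We may therefore make $H$ new by applying $\prod_{\ell^2\mid N}\ell(1-\mathrm{pr}_\ell)$, which multiplies $\tau$ by an integer prime to $p$.

Let $\mu=t_\ell-a_\ell\in\mathbb T$. By Lemma 7.2, $\tau'\mu P=\operatorname{pp}(F)$ for some $\tau'\notin\mathfrak m$ and $F\in\mathcal A$. Then $\tau'\mu H-t_pF$ is holomorphic, so it is killed by $\tau_0$. Applying $\mathcal G$ gives $\tau_0\tau'\mu\,\mathcal G(H)=0$.

The module $\mathbb T\,\mathcal G(H)$ is finite by Proposition 7.3, and we have just shown that its $\mathfrak m$-component is killed by $\mathfrak m$. Multiply $H$ and $\tau$ by an element of $\mathbb T\setminus\mathfrak m$ which projects onto this component. The new $P$ is still admissible, so $\mathcal G(H)\ne0$ by Proposition 7.3. ∎

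## 8. Borcherds products

Let $\Delta>1$ be a fundamental discriminant prime to $2Npd$, with $\Delta\equiv s^2\bmod4N$. In this section, principal parts are supported on indices $D=dn^2$ with $n$ prime to $2N\Delta$. Define divisors on $X_0(N)$ by
$$Z(D,r)=\sum_{\mathcal Q}\chi_\Delta(\mathcal Q)\,[z_{\mathcal Q}],\qquad Z(P)=\sum P(D,r)Z(D,r).$$
Here $\mathcal Q$ runs over the $\Gamma_0(N)$-classes of positive definite forms $[Na,b,c]$ of discriminant $D\Delta$ with $b\equiv rs\bmod2N$. The point $z_{\mathcal Q}$ is the root of $\mathcal Q$, and $\chi_\Delta$ is the genus character of [GKZ].

The divisor $Z(P)$ is defined over $\mathbf Q(\sqrt\Delta)$, and its conjugate is $-Z(P)$ [BO, §5]. In particular it has degree zero, and we may define
$$y_{\Delta,d}=\pi(Z(P_0))\in E^\Delta(\mathbf Q).$$
The norm relations for Heegner points give $T_\ell Z(P)=Z(t_\ell P)$ for $\ell\nmid2N\Delta$; see [GKZ] and [BO, §7].

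**Theorem 8.1** ([BO, Theorems 6.1 and 6.2]). *For $H\in\mathcal A$ with principal part as above, the product*
$$\Psi(H)=\prod_{n\ge1}\ \prod_{b\bmod\Delta}\bigl(1-e^{2\pi ib/\Delta}q^n\bigr)^{(\frac\Delta b)\,c_H(\Delta n^2,\,sn)}$$
*is a meromorphic modular function for $\Gamma_0(N)$, with a character of finite order. Its divisor is $Z(\operatorname{pp}H)$.*

Suppose that $(\Delta/p)=-1$. The completion of $\mathbf Q(\sqrt\Delta)$ at $p$ is then the unramified quadratic extension $\mathbf Q_{p^2}$. Let $\sigma$ be its Frobenius automorphism.

**Proposition 8.2.** *Suppose that $\operatorname{pp}(H)=t_pP$ and that $\mathcal G(H)$ is killed by $\mathfrak m$. If the class of $Z(P)$ lies in $pJ(\mathbf Q_{p^2})$, then the coefficient of $\mathcal G(H)$ at $(\Delta,s)$ is zero.*

*Proof.* Write $[Z(P)]=pb$. By Theorem 8.1, the class $T_p[Z(P)]$ is torsion, and hence so is $T_pb$.

The torsion subgroup of $J(\mathbf Q_{p^2})$ is finite. By the Eichler–Shimura relation, every constituent of its $\mathfrak m$-torsion lies in a successive extension of copies of $\bar\rho$, and $\bar\rho^{I_p}=0$. This remains true if we omit the $t_\ell$ with $\ell\mid\Delta$. So the torsion subgroup is killed by some $\tau\notin\mathfrak m$ not involving these $t_\ell$. Multiplying $P$, $H$ and $b$ by $\tau$ multiplies $\mathcal G(H)$ by a unit. We may thus assume that $T_pb=0$.

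The divisor of $\Psi=\Psi(H)$ is now principal. By the maximum principle, $\Psi$ is a rational function. It is defined over $\mathbf Q(\sqrt\Delta)$, since its divisor is and $\Psi(\infty)=1$.

Represent $b$ by a divisor $B$ whose closure in the smooth model of $X_0(N)$ over $\mathbf Z_{p^2}$ avoids the cusps. This is possible because a regular semilocal ring has trivial divisor class group. Write
$$Z(P)-pB=\operatorname{div}h,\qquad T_pB=\operatorname{div}u,\qquad h(\infty)=u(\infty)=1.$$
All points in these divisors have integral $j$-invariant. Hence $h$ and $u$ lie in $1+q\mathbf Z_{p^2}[[q]]$. Comparing divisors gives
$$\Psi=u^p\cdot h(q^p)\prod_{\zeta^p=1}h(\zeta q^{1/p}).\tag{8.1}$$

For $g\in1+q\mathbf Z_{p^2}[[q]]$, write $q\,\frac{d}{dq}\log g=\sum b_g(n)q^n$. Taking the logarithm of $g(q)^p\equiv g^\sigma(q^p)\bmod p$ gives Dwork's congruences
$$b_g(p^i)\equiv\sigma b_g(p^{i-1})\pmod{p^i}.$$
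By (8.1),
$$b_\Psi(1)=b_h(p)+p\,b_u(1),\qquad b_\Psi(p)=b_h(p^2)+p\,b_h(1)+p\,b_u(p).$$
Applying Dwork's congruences to $h$ and $u$, and using $\sigma^2=1$, we obtain
$$\frac{b_\Psi(p)-\sigma b_\Psi(1)}p\equiv b_h(1)\equiv\sigma b_\Psi(1)\pmod p.\tag{8.2}$$

On the other hand, evaluating the Gauss sums in the product expansion gives
$$b_\Psi(m)=-\sqrt\Delta\,\sum_{n\mid m}\Bigl(\frac\Delta{m/n}\Bigr)\,n\,c_H(\Delta n^2,sn).$$
So $\sigma b_\Psi(1)=\sqrt\Delta\,c_H(\Delta,s)$, and the left side of (8.2) equals $-\sqrt\Delta\,c_H(p^2\Delta,ps)$. Thus (8.2) says that $c_H(\Delta,s)+c_H(p^2\Delta,ps)\equiv0\bmod p$. ∎

*Proof of Theorem 1.3.* Take $d$ from Lemma 7.1, and take $\tau$ and $H$ from Proposition 7.4. Let $m$ be any positive multiple of $d$ divisible by every $\ell$ for which $t_\ell$ occurs in $\tau e$. By Lemma 5.6, $\mathcal G(H)$ has a non-zero coefficient at some $(\Delta,s)$ with $\Delta$ squarefree and prime to $2Npm$.

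Since $\mathcal G(H)$ is holomorphic and supported on $(D/p)=-1$, this $\Delta$ is a fundamental discriminant greater than $1$. Varying $m$ gives infinitely many such $\Delta$.

By Proposition 8.2, the class $\tau e\,[Z(P_0)]$ is not in $pJ(\mathbf Q_{p^2})$. As $e$ factors through $\pi$, the point $y_{\Delta,d}$ is not in $pE(\mathbf Q_{p^2})$. In particular it is not in $pE^\Delta(\mathbf Q_p)$. ∎

## 9. Quadratic twists of rank one

Let $\Delta$ and $d$ be as in Theorem 1.3. Put $A=E^\Delta$ and $K=\mathbf Q(\sqrt{d\Delta})$. Every prime dividing $N$ splits in $K$. By Assumption 1.2, all component groups of $A$ over $\mathbf Q$ and over $K$ have order prime to $p$.

### 9.1. Descent

**Proposition 9.1.** *The group $\operatorname{Sel}_p(A/K)$ has order $p$ and is generated by $y_{\Delta,d}$.*

*Proof.* We check that Kolyvagin's argument, as presented in [Gro], applies to the genus character.

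Let $y_n\in E(K[n])$ be the Heegner point of conductor $n$. Let $\iota:E\to A$ be the isomorphism over $\mathbf Q(\sqrt\Delta)\subset K[1]$, and put $z_n=(\frac\Delta n)\iota(y_n)$. Under $\iota$, both $a_\ell$ and Frobenius at $\ell$ are multiplied by $(\frac\Delta\ell)$. So the $z_n$ satisfy the norm and congruence relations of [Gro, Proposition 3.7] for $A$. They also satisfy the formula for complex conjugation in [Gro, Proposition 5.3], with a sign independent of $n$. If $z=\operatorname{Tr}_{K[1]/K}z_1$, then $y_{\Delta,d}=\pm(z+\bar z)$.

Call $\ell\nmid Npd\Delta$ a *Kolyvagin prime* if its Frobenius on $K(A[p])$ is complex conjugation. Let $n$ be a squarefree product of such primes. The field $K[n]$ is unramified at $p$, so $A(K[n])[p]=0$. The construction of [Gro, §§4–6] therefore gives classes $c(n)\in H^1(K,A[p])$ with the following properties.

1. The class $c(1)$ is the Kummer class of $z$. It is non-zero and has sign $+$ under complex conjugation, because $z+\bar z\notin pA(K)$. The class $c(n)$ has sign $(-1)^{\#\{\ell\mid n\}}$.
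2. The class $c(n)$ satisfies the Selmer condition at all places not dividing $n$. At the bad places this follows from the orders of the component groups.
3. For $\ell\mid n$, the class $c(n)$ satisfies the Selmer condition at $\ell$ if and only if $c(n/\ell)_\ell=0$.

We use two further facts. First, if an eigenclass fails the Selmer condition exactly at one Kolyvagin prime $\ell$, then every Selmer class of the same sign vanishes at $\ell$ [Gro, Proposition 8.2].

Second, given independent eigenclasses, there are infinitely many Kolyvagin primes at which exactly a prescribed subset of them vanishes [Mc, §3]. This requires $A[p]$ to be absolutely irreducible over $K$, and $H^1(K(A[p])/K,A[p])$ to vanish. The former holds because $K$ is ramified outside $Np$, and so is disjoint from $\mathbf Q(E[p])$. The latter holds because the image of $I_p$ contains the scalars.

Suppose that $x$ is a non-zero Selmer class of sign $-$. Choose $\ell$ with $c(1)_\ell\ne0$ and $x_\ell\ne0$. Then $c(\ell)$ fails the Selmer condition exactly at $\ell$, so $x_\ell=0$. This is a contradiction.

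Suppose next that $x$ is a Selmer class of sign $+$ independent of $c(1)$. Choose $\ell$ with $c(1)_\ell\ne0$, so that $c(\ell)\ne0$. Choose $\ell'\ne\ell$ with
$$c(1)_{\ell'}=0,\qquad c(\ell)_{\ell'}\ne0,\qquad x_{\ell'}\ne0.$$
Then $c(\ell')$ is a Selmer class of sign $-$, and hence is zero. So $c(\ell\ell')$ fails the Selmer condition exactly at $\ell'$. This forces $x_{\ell'}=0$, again a contradiction. ∎

Since $\operatorname{Sel}_p(A/K)=\operatorname{Sel}_p(A/\mathbf Q)\oplus\operatorname{Sel}_p(E^d/\mathbf Q)$, the curve $A$ has property (1) of Theorem 1.1, and $\operatorname{Sel}_p(E^d/\mathbf Q)=0$. Property (2) then follows from Theorem 1.3.

### 9.2. The fine Selmer group

Let $\operatorname{Sel}_0(A/F)\subset H^1(F,A[p^\infty])$ be the group of classes which are locally trivial everywhere. Properties (1) and (2) give $\operatorname{Sel}_0(A/\mathbf Q)=0$.

As $A(\mathbf Q_\infty)[p]=0$, every Galois-invariant class in $\operatorname{Sel}_0(A/\mathbf Q_\infty)$ descends to $\mathbf Q$. The local restriction maps are injective. At $\ell\ne p$, the kernel has order equal to the $p$-part of the Tamagawa number [Gre, §3]. At $p$, the kernel vanishes because $A$ has no $p$-torsion over $\mathbf Q_{\infty,p}$.

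The descended class therefore lies in $\operatorname{Sel}_0(A/\mathbf Q)=0$. A non-zero discrete $p$-primary module for $\mathbf Z_p$ has non-zero invariants, so $\operatorname{Sel}_0(A/\mathbf Q_\infty)=0$. This is property (3).

It follows that $A(\mathbf Q_n)\otimes\mathbf Q_p$ injects, by the logarithm, into $\mathbf Q_{n,p}$. The latter is the regular representation of $\operatorname{Gal}(\mathbf Q_n/\mathbf Q)$. Hence $e_n\le1$ for all $n$, and both products in §1 equal $1$.

### 9.3. The $p$-adic $L$-functions

Let $x$ generate $A(\mathbf Q)$ modulo torsion. With $\Omega$ denoting the real period, put
$$c_1=\frac{L'(A,1)}{\Omega_A\,\hat h(x)},\qquad c_0=\frac{L(E^d,1)}{\Omega_{E^d}}.$$
The Gross–Zagier formula for the genus character [GZ, Theorem I.6.3] gives $c_0c_1=\hat h(z)/\hat h(x)$ up to a rational $p$-adic unit. Here we use that $p\nmid d\Delta$ and that the Manin constant is prime to $p$ [Ma]. The group $A(K)$ has rank one and $z\notin pA(K)$, so
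$$\operatorname{ord}_p(c_0)+\operatorname{ord}_p(c_1)=0.\tag{9.1}$$
Also $\operatorname{ord}_p(c_0)\ge0$, by the integrality of modular symbols, since $a_p-p-1$ is a unit.

Let $\alpha^2=-p$. Pollack [Po] writes the $p$-adic $L$-function of $A$ as
$$L_{p,\alpha}=L_p^+\log_p^++\alpha L_p^-\log_p^-,\qquad L_p^\pm\in\mathbf Z_p[[X]],\qquad\log_p^\pm(0)=1/p.$$
Since $L(A,1)=0$, we have $L_p^+=aX+\cdots$ and $L_p^-=bX+\cdots$ with $a,b\in\mathbf Z_p$. Put $X=(1+p)^{s-1}-1$. Then $L'_{p,\alpha}(1)=u(a+\alpha b)$, where $u=\log_p(1+p)/p$ is a unit.

Kobayashi's $p$-adic Gross–Zagier formula [Ko, Corollary 1.3] states that
$$(1-1/\alpha)^{-2}L'_{p,\alpha}(1)=c_1\,h_\alpha(x).\tag{9.2}$$
Here $h_\alpha$ is the $p$-adic height for the splitting of the Hodge filtration by the corresponding Frobenius eigenline. We ignore signs and powers of $2$ in the normalizations.

Following Perrin-Riou [PR], subtract the formulas (9.2) for $\alpha$ and $-\alpha$. The difference of the left sides is
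$$-\frac{2up\,\alpha}{(1+p)^2}\,\bigl(2a-(p-1)b\bigr).$$

Let $\omega_A$ be a Néron differential, and let $\mathrm F$ be the crystalline Frobenius. By supersingularity, $\omega_A$ and $\nu=\mathrm F\omega_A/p$ form a basis of $H^1_{\mathrm{dR}}(A/\mathbf Z_p)$. The two eigenlines are spanned by $\nu\pm(\alpha/p)\omega_A$. By the formula for a change of splitting,
$$h_\alpha(x)-h_{-\alpha}(x)=(\text{unit})\cdot\frac\alpha p\,\log_{\omega_A}(x)^2.$$

Property (2) says that $\operatorname{ord}_p\log_{\omega_A}(x)=1$. Comparing valuations, we obtain
$$\operatorname{ord}_p\bigl(2a-(p-1)b\bigr)=\operatorname{ord}_p(c_1).$$
In particular $\operatorname{ord}_p(c_1)\ge0$. By (9.1), both $c_0$ and $c_1$ are then units. Hence $a$ or $b$ is a unit, which is property (4).

### 9.4. The general case

**Theorem 9.2.** *Let $E/\mathbf Q$ have good supersingular reduction at $p\ge5$ and satisfy Assumption 1.2. Then there are infinitely many fundamental discriminants $D$, prime to $Np$, such that every prime dividing $N$ splits in $\mathbf Q(\sqrt D)$ and $E^D$ has properties (1)–(4) of Theorem 1.1.*

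*Proof.* We have proved this when the root number is $-1$. Suppose that it is $+1$.

Let $c$ be complex conjugation, and let $C=\bar\rho(I_p)$. The group $C$ acts simply transitively on $E[p]\setminus\{0\}$. So the coset $\bar\rho(c)C$ contains at most $p+1$ elements with the eigenvalue $1$, and at most $p+1$ with the eigenvalue $-1$. It contains exactly $p+1$ elements of determinant $1$. As $3(p+1)<p^2-1$, some $g\in cI_p$ has none of these three properties.

Choose a prime $\ell_0\nmid2Np$ with Frobenius $g$ on $\mathbf Q(E[p],\zeta_{8N})$. Then $\ell_0\equiv-1\bmod8N$. The choice of $g$ says that Frobenius at $\ell_0$ does not have the eigenvalue $1$ on $\operatorname{ad}^0\bar\rho(1)$. So $E^{-\ell_0}$ satisfies Assumption 1.2 and has root number $-1$. Apply the first case to this curve, and take $D=-\ell_0\Delta$. ∎

Theorem 1.1 is the semistable case of Theorem 9.2.

## References

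[BS] M. Bhargava, C. Skinner, *A positive proportion of elliptic curves over Q have rank one*, J. Ramanujan Math. Soc. 29 (2014).

[Bo] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions*, Duke Math. J. 97 (1999).

[Bro] S. Brochard, *Proof of de Smit's conjecture: a freeness criterion*, Compos. Math. 153 (2017).

[Bru] J. Bruinier, *Nonvanishing modulo ℓ of Fourier coefficients of half-integral weight modular forms*, Duke Math. J. 98 (1999).

[BO] J. Bruinier, K. Ono, *Heegner divisors, L-functions and harmonic weak Maass forms*, Ann. of Math. 172 (2010).

[Bu] A. Burungale, *On the non-triviality of the p-adic Abel–Jacobi image of generalised Heegner cycles modulo p, I*, J. Algebraic Geom. 29 (2020).

[By] D. Byeon, *Indivisibility of class numbers and Iwasawa λ-invariants of real quadratic fields*, Compos. Math. 126 (2001).

[CG1] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

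[CG2] F. Calegari, D. Geraghty, *Minimal modularity lifting for nonregular symplectic representations*, Duke Math. J. 169 (2020).

[Ci] B. Cipra, *On the Niwa–Shintani theta-kernel lifting of modular forms*, Nagoya Math. J. 91 (1983).

[CS] J. Coates, R. Sujatha, *Fine Selmer groups of elliptic curves over p-adic Lie extensions*, Math. Ann. 331 (2005).

[DDT] H. Darmon, F. Diamond, R. Taylor, *Fermat's Last Theorem*, Current Developments in Mathematics (1995).

[Di] F. Diamond, *The Taylor–Wiles construction and multiplicity one*, Invent. Math. 128 (1997).

[EZ] M. Eichler, D. Zagier, *The Theory of Jacobi Forms*, Birkhäuser, 1985.

[GS] W. T. Gan, G. Savin, *Representations of metaplectic groups II: Hecke algebra correspondences*, Represent. Theory 16 (2012).

[Gre] R. Greenberg, *Iwasawa theory for elliptic curves*, Lecture Notes in Math. 1716 (1999).

[Gro] B. Gross, *Kolyvagin's work on modular elliptic curves*, in *L-functions and Arithmetic*, Cambridge, 1991.

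[GKZ] B. Gross, W. Kohnen, D. Zagier, *Heegner points and derivatives of L-series II*, Math. Ann. 278 (1987).

[GZ] B. Gross, D. Zagier, *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986).

[GKO] P. Guerzhoy, Z. Kent, K. Ono, *p-adic coupling of mock modular forms and shadows*, Proc. Natl. Acad. Sci. USA 107 (2010).

[Jo] N. Jochnowitz, *A p-adic conjecture about derivatives of L-series attached to modular forms*, Contemp. Math. 165 (1994).

[Ko] S. Kobayashi, *The p-adic Gross–Zagier formula for elliptic curves at supersingular primes*, Invent. Math. 191 (2013).

[KL] D. Kriz, C. Li, *Goldfeld's conjecture and congruences between Heegner points*, Forum Math. Sigma 7 (2019).

[KP] M. Kurihara, R. Pollack, *Two p-adic L-functions and rational points on elliptic curves with supersingular reduction*, in *L-functions and Galois Representations*, Cambridge, 2007.

[Le] A. Lei, *Algebraic structure and characteristic ideals of fine Mordell–Weil groups and plus/minus Mordell–Weil groups*, arXiv:2307.12054.

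[LS] A. Lei, R. Sujatha, *On fine Selmer groups and the greatest common divisor of signed and chromatic p-adic L-functions*, arXiv:2103.06150.

[Ma] B. Mazur, *Rational isogenies of prime degree*, Invent. Math. 44 (1978).

[Mc] W. McCallum, *Kolyvagin's work on Shafarevich–Tate groups*, in *L-functions and Arithmetic*, Cambridge, 1991.

[McG] W. McGraw, *The rationality of vector valued modular forms associated with the Weil representation*, Math. Ann. 326 (2003).

[OS] K. Ono, C. Skinner, *Fourier coefficients of half-integral weight modular forms modulo ℓ*, Ann. of Math. 147 (1998).

[PR] B. Perrin-Riou, *Fonctions L p-adiques d'une courbe elliptique et points rationnels*, Ann. Inst. Fourier 43 (1993).

[Po] R. Pollack, *On the p-adic L-function of a modular form at a supersingular prime*, Duke Math. J. 118 (2003).

[Pr] K. Prasanna, *On p-adic properties of central L-values of quadratic twists of an elliptic curve*, Canad. J. Math. 62 (2010).

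[Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).

[Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).

[SZ] N.-P. Skoruppa, D. Zagier, *Jacobi forms and a certain space of modular forms*, Invent. Math. 94 (1988).

[Wa] J.-L. Waldspurger, *Sur les coefficients de Fourier des formes modulaires de poids demi-entier*, J. Math. Pures Appl. 60 (1981).

[Wi] G. Wiese, *On Galois representations of weight one*, Doc. Math. 19 (2014).

[Wu] C. Wuthrich, *Iwasawa theory of the fine Selmer group*, J. Algebraic Geom. 16 (2007).
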